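\documentclass[10pt]{amsart}
\usepackage[a4paper,left=2.5cm,right=2.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\iu}{\sqrt{-1}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title[Discrete representations via knotted necklaces]{Infinitely many
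components of discrete representations of a hyperbolic $3$-lattice via knotted
necklaces in Hopf manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a cocompact lattice in $\Isom(\HH^3)$ whose space of discrete and
faithful representations into $\Isom(\HH^4)$, although compact, has infinitely
many connected components. The components are distinguished by the exterior of a
knot in $S^1\times S^2$. This exterior is not a locally constant function of the
representation, but we prove that its level sets are closed and apply a theorem
of Sierpi\'nski. We also obtain a closed hyperbolic $3$-manifold whose convex
cocompact uniformizations by domains in $S^3$ form infinitely many components.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A cocompact lattice of $\HH^3$ is rigid in $\HH^3$, but it may deform in
$\HH^4$. These deformations obey strong finiteness theorems. The discrete and
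faithful ones form a compact space \cite{Mor}, and in the torsion-free case the
quotient manifolds have only finitely many tangential and
intersection-preserving homotopy types \cite{Bel}. On the other hand, not all of
them are quasi-Fuchsian, since the limit set can be a wildly knotted sphere
\cite{AT,Ap91}. One is thus led to ask whether the compact deformation space of
a fixed lattice has finitely many connected components.

We show that the answer is negative. Our lattice is generated by the reflections
in a periodic pattern of spheres along a knotted tube, together with the
translation of that pattern. When the translation is replaced by suitable
loxodromic elements, the same spheres tie infinitely many different knots in
$S^1\times S^2$. We then prove that the exterior of the knot cannot change in a
connected family of discrete and faithful representations, even if the family
leaves the convex cocompact locus.

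\subsection{Discrete and faithful representations}
Let $G=\Isom(\HH^4)$, with identity component $G^0$. For a finitely generated
group $\Gamma$, write
\[
\DD(\Gamma):=\{\rho\colon\Gamma\to G\text{ discrete and faithful}\}/G^0,
\]
with the topology of algebraic convergence, and let
$\CC(\Gamma)\subset\DD(\Gamma)$ be the convex cocompact locus.

\begin{theorem}\label{thm:main}
There is a cocompact lattice $\Gamma<\Isom(\HH^3)$ such that the compact space
$\DD(\Gamma)$ has infinitely many connected components. More precisely, there is
a convergent sequence of faithful convex cocompact representations
$\rho_q\colon\Gamma\to G$ which lie in pairwise distinct components of
$\DD(\Gamma)$. In particular, $\DD(\Gamma)$ is not locally connected.
\end{theorem}

The closest earlier results are due to Apanasov and Tetenov \cite{AT} and
Apanasov \cite{Ap91}, who found lattices with convex cocompact representations
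outside the quasi-Fuchsian component; see the survey \cite{Ap16}. For surface
groups, Gromov, Lawson and Thurston \cite{GLT} distinguished convex cocompact
representations by Euler numbers and by knotted limit sets. In these
constructions the group is chosen after the knot or the Euler number. To our
knowledge, no lattice with infinitely many components was known, either for
$\DD(\Gamma)$ or for $\CC(\Gamma)$.

The situation in $\HH^3$ is different. Deformation spaces there can fail to be
locally connected \cite{Bro}. However, by \cite{ACM} and the density theorem
\cite{NS,Ohs}, that of a one-ended torsion-free Gromov hyperbolic group has
finitely many components.

\subsection{Knot exteriors}
Let $\beta,\beta'$ be a basis of $H_1(T^2;\Z)$, and let $K$ be a knot in
$T^2\times I$ homotopic to $\beta$, with exterior $Y$. For $q\in\Z$, denote by
$Y(q)$ the Dehn filling of $Y$ along the slope $q\beta-\beta'$ on both
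components of $T^2\times\partial I$. It is the exterior of a knot in
$S^1\times S^2$. Theorem \ref{thm:main} is deduced from the following statement.

\begin{theorem}\label{thm:knots}
For every such $K$, there exist a cocompact lattice $\Gamma_K<\Isom(\HH^3)$, a
union $\DD_0$ of components of $\DD(\Gamma_K)$, and a function $E$ from $\DD_0$
to the set of homeomorphism types of compact $3$-manifolds, such that:
\begin{enumerate}
\item The function $E$ is constant on every component of $\DD_0$.
\item For all large $q$ there is a convex cocompact $[\rho_q]\in\DD_0$ with
$E(\rho_q)\cong Y(q)$, and the sequence $(\rho_q)$ converges.
\end{enumerate}
\end{theorem}

On the convex cocompact locus, topological invariants are locally constant by
structural stability. No such argument gives (1): for the knot used in Theorem
\ref{thm:main}, the function $E$ takes infinitely many values in every
neighborhood of $\lim\rho_q$. We prove instead that the level sets of $E$ are
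closed. There are countably many of them, and a continuum admits no nontrivial
countable partition into closed sets.

\subsection{Flat conformal structures}
The representations $\rho_q$ also uniformize fixed closed manifolds.

\begin{theorem}\label{thm:conformal}
Let $\Gamma$ and $\rho_q$ be those constructed for Theorem \ref{thm:main}. Let
$\Gamma'<\Gamma$ be any torsion-free orientation-preserving subgroup of finite
index, and let $M=\HH^3/\Gamma'$. Then:
\begin{enumerate}
\item The domain of discontinuity $\Omega_q$ of $\rho_q(\Gamma')$ has an
invariant contractible component whose quotient is diffeomorphic to $M$.
\item The closed $3$-manifolds $\Omega_q/\rho_q(\Gamma')$ have infinitely many
homeomorphism types.
\end{enumerate}
In particular, $\CC(\pi_1(M))$ has infinitely many components which contain
holonomies of uniformizable flat conformal structures on $M$.
\end{theorem}

\begin{remark}
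Scannell found hyperbolic $3$-manifolds whose space of all flat conformal
structures has infinitely many components; see \cite[Section 9]{Kap}. Theorem
\ref{thm:conformal} concerns structures with injective developing map, whose
holonomies lie in a compact set.
\end{remark}

The lattice in Theorem \ref{thm:main} contains reflections, and the proof uses
them. For its torsion-free subgroups we only separate components of the convex
cocompact locus. We leave the following open.

\begin{question}
Can the lattice in Theorem \ref{thm:main} be chosen torsion-free?
\end{question}

\subsection*{Organization}
Section \ref{sec:necklaces} studies periodic chains of balls and proves that
their exteriors are constant in compact connected families. Section
\ref{sec:pattern} defines the sphere pattern and the group $\Gamma_K$. In
Section \ref{sec:bending} we bend the pattern to obtain $\rho_q$ and show that
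$\Gamma_K$ is a lattice. The three theorems are proved in Section
\ref{sec:components}. Appendix \ref{apdx} checks the angles of the pattern.

\section{Necklaces in Hopf manifolds}\label{sec:necklaces}

\subsection{Periodic necklaces}
We write $S^3=\partial\HH^4=\R^3\cup\{\infty\}$, with coordinates
$(\zeta,s)\in\C\times\R$ on $\R^3$. For a conformal vector field $X$, let
$\exp(tX)$ be its flow. If $c=\exp X\in G^0$ is not elliptic, then $X$ is
conjugate to one of
\begin{equation}\label{eq:normal}
\bigl((\ell+\iu\theta)\zeta,\ \ell s\bigr)\quad(\ell\neq0),
\qquad
\bigl(\iu\theta\zeta,\ 1\bigr).
\end{equation}
In the first case $c$ is loxodromic, and we let $Q(c)$ be the Hopf manifold
$(\R^3\setminus\{0\})/\langle c\rangle$. In the second case $c$ is parabolic,
and we let $Q(c)=((\C\cup\{\infty\})\times\R)/\langle c\rangle$. In both cases
$Q(c)$ contains $(S^3\setminus\Fix c)/\langle c\rangle$. Every flow line crosses
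the unit sphere, respectively the sphere $\{s=0\}$, exactly once. So the flow of
$X$ identifies $Q(c)$ with $S^1\times S^2$, where $S^1=\R/\Z$ acts on the first
factor.

\begin{definition}
A \emph{necklace} of period $m$ consists of a non-elliptic $c\in G^0$ and closed
round balls $A_j,B_j\subset S^3$, $j\in\Z$, such that:
\begin{enumerate}[label=(N\arabic*)]
\item $A_{j+m}=cA_j$, $B_{j+m}=cB_j$ and $A_j\subset\inte B_j$;
\item $\partial A_j$ and $\partial A_{j+1}$ meet transversally in a circle;
\item $\inte B_j\cap\inte B_{j'}=\varnothing$ whenever $|j-j'|\geqslant2$.
\end{enumerate}
\end{definition}

The balls $B_j$ serve only to keep the $A_j$ apart in limits. By (N1) and (N3),
no $A_j$ contains a fixed point of $c$. The union of the $A_j$ is a tube
$D^2\times\R$, and it projects to a solid torus in $Q(c)$. The closure of the
complement of this solid torus is the \emph{exterior} of the necklace. The
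necklaces of period $m$ form a metrizable space, topologized by $c$ and the
balls of one period.

We will repeatedly use the following consequence of transversality. A finite
family of compact surfaces in general position in a $3$-manifold is ambient
isotopic to each of its $C^1$-small perturbations.

\begin{lemma}\label{lem:fibered}
Let $D$ be a closed disc. Any two smooth $S^1$-equivariant embeddings
$S^1\times D\to S^1\times S^2$ differ by a diffeomorphism of $S^1\times S^2$.
\end{lemma}

\begin{proof}
Such an embedding is $(t,x)\mapsto(t+f(x),\iota(x))$, where $f\colon D\to\R$ is
smooth and $\iota\colon D\to S^2$ is an embedding. Any two choices of $\iota$
differ by a diffeomorphism of $S^2$, and $f\circ\iota^{-1}$ extends to $S^2$.
\end{proof}

\subsection{Twisting sequences}
J{\o}rgensen observed that cyclic groups can converge geometrically to a
parabolic group of rank two; see \cite{JMa}. We need an explicit form of this
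phenomenon. A vector of $\R^3$ is identified with a constant vector field.

\begin{definition}
A sequence $c_k=\exp X_k$ of non-elliptic similarities of $\R^3$ is
\emph{twisting} if there are similarity vector fields $X_k'$ and integers $q_k$
with $|q_k|\to\infty$ such that:
\begin{enumerate}[label=(T\arabic*)]
\item $[X_k,X_k']=0$, and $X_k\to\beta$, $X_k'\to\beta'$ for linearly
independent vectors $\beta,\beta'$;
\item the flow of $q_kX_k-X_k'$ is the rotation about a line, with least period
$1$.
\end{enumerate}
\end{definition}

Given a twisting sequence, let $\Lambda=\Z\beta+\Z\beta'$, let $e$ be a unit
vector orthogonal to $\Lambda$, and let
$V_R=\{x:|\langle x,e\rangle|\leqslant R\}$. Thus $V_R/\Lambda=T^2\times I$.
Define
\[
\Psi_k(u\beta+v\beta'+re):=\exp(uX_k+vX_k')(re).
\]
Then $\Psi_k\to\mathrm{id}$ smoothly on compact sets, and
\begin{equation}\label{eq:equivariance}
\Psi_k(x+\beta)=c_k\Psi_k(x),\qquad \Psi_k(x+\beta')=c_k^{q_k}\Psi_k(x).
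\end{equation}

\begin{lemma}\label{lem:chart}
Fix $R>0$. For large $k$, the map $\Psi_k$ induces an embedding
$\psi_k\colon V_R/\Lambda\to Q(c_k)$, and $Q(c_k)$ is obtained from its image by
filling both boundary tori along the slope $q_k\beta-\beta'$. Two points of
$V_R$ have the same image under $\Psi_k$ if and only if they differ by an
element of $\Z(q_k\beta-\beta')$.
\end{lemma}

\begin{proof}
Take the line in (T2) as the $s$-axis. Since $X_k$ commutes with the rotation,
it is as in \eqref{eq:normal} after a similarity preserving that axis. Hence the
torus $\R^2/\Z^2$ acts on $Q(c_k)=S^1\times S^2$ by $\exp(uX_k+vX_k')$. The
direction $(1,0)$ translates the first factor and the direction $(q_k,-1)$
rotates the second. These two vectors form a basis of $\Z^2$, so the action is
free away from the two polar circles. Its orbits are the level sets of the
height function of $S^2$.

For large $k$, the vectors $X_k,X_k',e$ are independent along the segment
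$[-Re,Re]$. Therefore this segment avoids the axis, and the height function has
nonzero derivative along it. This proves the first assertion. The second follows
from it and \eqref{eq:equivariance}.
\end{proof}

\begin{corollary}\label{cor:filling}
Suppose that a sequence of necklaces $(c_k,A_{k,j},B_{k,j})$ of period $m$
converges to a necklace $(c,A_j,B_j)$, and that $(c_k)$ is twisting. Suppose
that $\bigcup_jA_j$ is disjoint from its translates by
$\Lambda\setminus\Z\beta$. Let $Y$ be the exterior of its image in
$V_R/\Lambda$, for $R$ large. Then the exterior of the $k$-th necklace is
homeomorphic to $Y(q_k)$ for large $k$.
\end{corollary}

\begin{proof}
Pull back the balls $A_{k,j}$ of one period by the local inverses of $\Psi_k$
near $A_j$. They converge smoothly to the $A_j$. So the solid torus of the
$k$-th necklace is the image under $\psi_k$ of a solid torus isotopic to the
image of $\bigcup_jA_j$. Now apply Lemma \ref{lem:chart}.
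\end{proof}

\subsection{Dehn fillings}
We use the torus decomposition and the geometrization of $3$-manifolds; see
\cite{AFW}. We also use Thurston's Dehn surgery theorem
\cite[Chapters 5 and 6]{Thu} in the following form. Fill a fixed nonempty set of
cusps of an orientable finite-volume hyperbolic $3$-manifold $Z$, along slopes
which leave every finite set on each of these cusps. Then the filled manifolds
are eventually hyperbolic, and their volumes are less than $\vol(Z)$ and
converge to it.

Let $K\subset V_R/\Lambda$ be a knot homotopic to $\beta$, with exterior $Y$,
and let $c$ be the translation by $\beta$. Then $K$ lifts to a knot in
$\R^3/\langle c\rangle\subset Q(c)$. Denote the exterior of this lift in $Q(c)$
by $Y(\infty)$.

\begin{lemma}\label{lem:dichotomy}
Either $Y(q)\cong Y(\infty)$ for every $q\in\Z$, or each homeomorphism type
occurs among the $Y(q)$ for only finitely many $q$.
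\end{lemma}

\begin{proof}
Let $T_\pm$ be the boundary tori of $V_R/\Lambda=T^2\times I$. Since $K$ is not
contained in a ball, $Y$ is irreducible. It is not a solid torus, so its
boundary is incompressible.

Every torus $F$ of the torus decomposition of $Y$ is separating. Suppose that
$F$ separates $T_+$ from $T_-$. Then the projection $F\to T^2$ has degree
$\pm1$, so it is an isomorphism on $\pi_1$. By \cite[Section 3]{Wal}, $F$ is
parallel to both $T_+$ and $T_-$ in $T^2\times I$. As $K$ lies on one side of
$F$, this torus is boundary parallel in $Y$, a contradiction. Thus $T_+$ and
$T_-$ belong to the same piece $Z$.

Suppose that $Z$ is hyperbolic. For large $|q|$, the pieces of $Y(q)$ are those
of $Y$, with $Z$ replaced by a hyperbolic filling of $Z$. The total volume of
the hyperbolic pieces of $Y(q)$ is then less than that of $Y$, and converges to
it as $|q|\to\infty$. This gives the second alternative.

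Suppose that $Z$ is Seifert fibered. It contains a vertical annulus from $T_+$
to $T_-$. This annulus is incompressible in $T^2\times I$, hence isotopic to
$\gamma\times I$ for an essential simple closed curve $\gamma$
\cite[Section 3]{Wal}. It misses $K$, so $\gamma\cdot\beta=0$ and
$\gamma=\pm\beta$. Therefore $K$ can be isotoped into a solid torus
$S^1\times D$ whose circles are straight lines in the direction $\beta$. The
isotopy lifts to $\R^3/\langle c\rangle$, so it changes neither $Y(q)$ nor
$Y(\infty)$. The filling of $T^2\times I$ along $q\beta-\beta'$ is
$S^1\times S^2$, where $S^1$ acts by translation in the direction $\beta$. Our
solid torus embeds equivariantly in this filling and in $Q(c)$. Lemma
\ref{lem:fibered} now gives $Y(q)\cong Y(\infty)$.
\end{proof}

\subsection{Limits of necklaces}

\begin{proposition}\label{prop:closed}
For each compact $3$-manifold $E$, the necklaces with exterior homeomorphic to
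$E$ form a closed subset of the space of necklaces of period $m$.
\end{proposition}

\begin{proof}
Let $(c_k,A_{k,j},B_{k,j})\to(c,A_j,B_j)$, where every term of the sequence has
exterior $E$. We may pass to subsequences and conjugate by convergent sequences
in $G^0$.

If $c$ is loxodromic, we may assume that $c_k=\exp X_k$, where the $X_k$ are of
the first form in \eqref{eq:normal} and converge. The identifications of
$Q(c_k)$ with $S^1\times S^2$ converge to that of $Q(c)$. So the solid tori are
eventually isotopic to the limiting one, and the claim follows.

Now let $c$ be parabolic. We may assume that every $c_k$ fixes $\infty$ and that
its rotational part has vertical axis and angle $\theta_k\in[-\pi,\pi]$, with
$\theta_k\to\theta$. Then $c_k=\exp X_k$, where
\[
X_k=(\mu_k\zeta+b_k,\ \ell_ks+h_k),\qquad \mu_k=\ell_k+\iu\theta_k,
\qquad \ell_k\to0.
\]
Since $(e^\mu-1)/\mu$ does not vanish for $|\operatorname{Im}\mu|\leqslant\pi$,
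the fields $X_k$ converge to $X=(\iu\theta\zeta+b,h)$, and $c=\exp X$. As $c$
has no fixed point in $\R^3$, either $h\neq0$, or $X$ is a nonzero constant
vector $\beta=(b,0)$. Let $\Pi$ be the plane $\{s=0\}$ in the first case, and
the plane $\beta^\perp$ in the second. Every flow line of $X$ crosses $\Pi$
exactly once. Choose a closed disc $D\subset\Pi$ so large that the flow lines
through its interior cover $\bigcup_jA_j$. For large $k$, the maps
\[
\Theta_k\colon\R\times D\longrightarrow\R^3,\qquad
\Theta_k(t,x)=\exp(tX_k)x,
\]
are immersions. They converge smoothly on compact sets to the embedding $\Theta$
defined in the same way by $X$.

\medskip\noindent\emph{Case 1: infinitely many $\Theta_k$ are injective.}
They induce equivariant embeddings $S^1\times D\to Q(c_k)$. The pullbacks of the
balls $A_{k,j}$ converge smoothly to the pullbacks of the $A_j$ by $\Theta$. By
Lemma \ref{lem:fibered}, the limiting necklace has exterior $E$.

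\medskip\noindent\emph{Case 2: $\Theta_k$ is not injective for large $k$.}
We show that a subsequence of $(c_k)$ is twisting. There are $x_k,y_k\in D$ and
$t_k\neq0$ with $\exp(t_kX_k)x_k=y_k$. Since $\Theta$ is an embedding,
$|t_k|\to\infty$. A solution of $\dot s=\ell_ks+h_k$ with $h_k\neq0$ vanishes at
most once, so $h=0$. Thus $X=\beta$, $\mu_k\to0$ and $b_k\to b\neq0$. Also
$\mu_k\neq0$, because a translation flow transverse to $\Pi$ does not return
to $\Pi$.

Put $z_k=-b_k/\mu_k$. The flow multiplies $\zeta-z_k$ by $e^{t\mu_k}$, and $D$
is bounded. Hence
\[
e^{t_k\mu_k}=1+O(|\mu_k|).
\]
Taking absolute values gives $t_k\ell_k=O(|\mu_k|)$. Therefore
$\ell_k=o(|\mu_k|)$ and $|\theta_k|/|\mu_k|\to1$. Set $\omega_k=2\pi/\theta_k$.
Taking arguments gives
\[
t_k=p_k\omega_k+O(1),\qquad p_k\in\Z,
\]
and $p_k\neq0$ since $|t_k|\to\infty$. Consider the commuting vector fields
\[
J_k=\bigl(\iu(\zeta-z_k),\,0\bigr),\qquad
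Z_k=\omega_kX_k-2\pi J_k=\omega_k\bigl(\ell_k(\zeta-z_k),\ \ell_ks+h_k\bigr).
\]
The linear part of $p_kZ_k$ is the scalar $\delta_k=p_k\omega_k\ell_k$, which
tends to $0$. The map $\exp(p_kZ_k)=\exp(p_k\omega_kX_k)$ moves $x_k$ a bounded
distance, and this displacement is
\[
\frac{e^{\delta_k}-1}{\delta_k}\,p_kZ_k(x_k),
\]
with the fraction read as $1$ if $\delta_k=0$. So $Z_k(x_k)$ is bounded, and
along a subsequence $Z_k$ converges to a constant vector $w$. The fields $Z_k$
and $J_k$ are pointwise orthogonal, and $\theta_kJ_k=X_k-Z_k/\omega_k\to\beta$.
Hence $w\perp\beta$.

Let $q_k=\lfloor\omega_k\rfloor$, and assume that $\omega_k-q_k\to\sigma$. Then
$|q_k|\to\infty$ and
\[
X_k':=q_kX_k-2\pi J_k=Z_k-(\omega_k-q_k)X_k
\longrightarrow\beta':=w-\sigma\beta.
\]
For integers $u,v$, the elements $c_k^{u+vq_k}=\exp(uX_k+vX_k')$ converge to the
translation by $u\beta+v\beta'$. If $v\neq0$, then $|u+vq_k|\to\infty$, so (N3)
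gives
\begin{equation}\label{eq:disjoint}
(\inte B_j+u\beta+v\beta')\cap\inte B_{j'}=\varnothing
\qquad\text{for all }j,j',u\text{ and all }v\neq0.
\end{equation}
If $w=0$, then by Dirichlet's approximation theorem there are arbitrarily short
vectors $u\beta+v\beta'$ with $v\neq0$. This contradicts \eqref{eq:disjoint}.
So $\beta,\beta'$ are independent, and $(c_k)$ is twisting.

By \eqref{eq:disjoint}, Corollary \ref{cor:filling} applies and gives
$Y(q_k)\cong E$ for all large $k$. The second alternative of Lemma
\ref{lem:dichotomy} is therefore excluded, so $E\cong Y(\infty)$. This is the
exterior of the limiting necklace.
\end{proof}

\begin{corollary}\label{cor:continuum}
In a continuous family of necklaces of period $m$, parametrized by a compact
connected Hausdorff space, all exteriors are homeomorphic.
\end{corollary}

\begin{proof}
There are countably many homeomorphism types of compact $3$-manifolds. By
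Proposition \ref{prop:closed}, they partition the parameter space into countably
many closed sets. Sierpi\'nski's theorem \cite[Theorem 6.1.27]{Eng} states that,
in such a partition of a compact connected Hausdorff space, only one set is
nonempty.
\end{proof}

\section{Reflection groups along a cubical knot}\label{sec:pattern}

We view $S^3$ as the set of future null rays in $\R^{4,1}$. A spacelike vector
$n$ determines the ball $B(n)=\{[x]:\langle x,n\rangle\geqslant0\}$. For
Euclidean balls of radii $r,r'$ whose centers are at distance $d$, the unit
vectors satisfy
\begin{equation}\label{eq:gram}
\langle n,n'\rangle=\frac{r^2+r'^2-d^2}{2rr'}.
\end{equation}
A \emph{causal} vector is a nonzero timelike or null vector. If $n+n'$ is future
causal, then $B(n)$ and $B(n')$ have disjoint interiors. Conversely, if $n,n'$
are unit vectors whose balls are disjoint, then $n+n'$ is future causal.

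\subsection{The sphere pattern}
Fix a knot $K\subset T^2\times I$ homotopic to $\beta$. We place it in
$\R^3/\Lambda$, where
\[
\Lambda=\Z\beta+\Z\beta',\qquad \beta=(N,0,0),\quad\beta'=(0,N,0),
\quad N\in10\Z.
\]
Let $\tau$ be the translation by $\beta$. For suitable $N>0$, we may assume that
$K$ is a simple closed edge path of the grid $(10\Z)^3/\Lambda$, and that a
$\tau$-invariant lift $\widetilde K$ has the following property.
\begin{itemize}
\item[($*$)] For each coordinate vector $e$, there is a set
$I_1\times I_2\times I_3\subset(10\Z)^3$, with each $I_i$ of size $3$, such that
$\widetilde K$ contains the edge $[g,g+10e]$ for all $g$ in this set.
\end{itemize}
Indeed, take a small ball meeting $K$ in one arc. In it choose $81$ disjoint
axis-parallel segments with rational endpoints, arranged as in ($*$), and
isotope the arc inside the ball until it contains them. Then replace the rest of
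$K$ by an isotopic path in a fine rational grid, and rescale.

Let $T$ and $T'$ be the unions of the cubes of side $1$ and $3$, respectively,
centered at the integer points of $\widetilde K$. Both $T/\tau$ and $T'/\tau$
embed in $\R^3/\Lambda$ as regular neighborhoods of $K$. The surface
$\Sigma=\partial T$ is a cylinder tiled by unit squares, and any two of its
vertices at distance $1$ span an edge of $\Sigma$.

We cover $\Sigma$ by the pattern of balls used by Apanasov
\cite[Section 2]{Ap16}. Let $a=(3-\sqrt7)/2$, and identify a square of $\Sigma$
with $[-\frac12,\frac12]^2$. The following balls are centered on it:
\[
\begin{array}{c|c|c}
\text{type}&\text{centers}&\text{radius}\\\hline
\mathrm{I}&(\pm\frac12,\pm\frac12)&r_1=1/\sqrt3\\[2pt]
\mathrm{II}&(\pm a,0),\ (0,\pm a)&r_2=a\sqrt{2/3}\\[2pt]
\mathrm{III}&(0,0)&r_3=a/\sqrt3
\end{array}
\]
Let $S$ be the set of all these centers. For $s\in S$, let $B_s=B(n_s)$ be the
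corresponding ball, with $n_s$ a unit vector. All these balls lie in $\inte T'$.

In each square, join every center of type II to the two nearest centers of type
I, the two nearest of type II, and the center of type III. Together with the
edges of $\Sigma$, this defines a triangulation $L$ of $\Sigma$. Label an edge
$st$ by $m_{st}=3$ if $s$ and $t$ have the same type, and by $m_{st}=2$
otherwise. Each triangle has labels $(2,2,3)$. Every three pairwise adjacent
vertices span a triangle, and no four vertices are pairwise adjacent. The next
lemma is checked in Appendix \ref{apdx}.

\begin{lemma}\label{lem:angles}
Let $s\neq t$. If $st$ is an edge of $L$, then
$\langle n_s,n_t\rangle=-\cos(\pi/m_{st})$. Otherwise
$B_s\cap B_t=\varnothing$.
\end{lemma}

The Gram matrix of each simplex is positive definite, so the spheres
$\partial B_s$ are in general position.

\begin{lemma}\label{lem:chamber}
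The open balls $\inte B_s$ cover $\Sigma$. The set
$P:=T\setminus\bigcup_s\inte B_s$ is homeomorphic to $D^2\times\R$. For a vertex,
an edge or a triangle $\Delta$ of $L$, the set
$P\cap\bigcap_{s\in\Delta}\partial B_s$ is a disc, an arc or a point,
respectively.
\end{lemma}

\begin{proof}
The three spheres of a triangle meet in two points, which are mirror images in
the plane of the triangle. Their midpoint $y$ lies in the three open balls. For
a point $x=\sum\lambda_ss$ of the triangle,
\[
\sum\lambda_s\bigl(|x-s|^2-|y-s|^2\bigr)=-|x-y|^2\leqslant0,
\]
so $x$ lies in one of the three open balls. Hence the open balls cover $\Sigma$,
and $P$ is a union of components of their complement.

The two points just considered lie in the interiors of the two unit cubes
adjacent to the square, and in no fourth ball. So exactly one of them is in $P$.
For an edge $st$, the other open balls remove two disjoint arcs from the circle
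$\partial B_s\cap\partial B_t$. Each removed arc has exactly one endpoint in
$P$, so exactly one of the two remaining arcs is in $P$. For a vertex $s$, the
other open balls remove a cyclic chain of discs from $\partial B_s$. Two closed
discs remain, each with one side on every neighboring sphere. By the case of
edges, exactly one of them is in $P$.

Let $U=\bigcup_sB_s$. The nerve of this cover is $L$. The nerve theorem gives a
homotopy equivalence $L\to U$ which maps each simplex $\Delta$ into the
star-shaped set $\bigcup_{s\in\Delta}B_s$. The inclusion $\Sigma\to U$ has the
same property, so it is homotopic to that map. Thus $U/\tau$ deformation
retracts onto the torus $\Sigma/\tau$.

This torus separates $U/\tau$, so the compact $3$-manifold $U^-=(U\cap T)/\tau$
is a retract of $U/\tau$. It follows that $U^-$ is aspherical and that its
boundary component $\Sigma/\tau$ includes by an isomorphism on $\pi_1$. By
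\cite[Theorem 10.2]{Hem}, $U^-\cong(\Sigma/\tau)\times I$. Hence $P/\tau$ is
obtained from the solid torus $T/\tau$ by removing a collar.
\end{proof}

\subsection{The group \texorpdfstring{$\Gamma_K$}{Gamma K}}
Define
\[
W=\bigl\langle\, S\ \big|\ s^2=1\text{ for }s\in S,\
(st)^{m_{st}}=1\text{ for each edge }st\text{ of }L\,\bigr\rangle,
\qquad
\Gamma_K=W\rtimes\langle\tau\rangle.
\]
Since $L/\tau$ is finite, $\Gamma_K$ is finitely presented. A \emph{pattern}
consists of a non-elliptic $c\in G^0$ and unit spacelike vectors $(n_s)_{s\in S}$
which satisfy $cn_s=n_{\tau s}$ and the conclusions of Lemma \ref{lem:angles}.
It defines a representation $\rho\colon\Gamma_K\to G$, which sends $\tau$ to $c$
and $s$ to the reflection in $n_s$. We write $\rho_\infty$ for the
representation given by the Euclidean pattern above.

\begin{lemma}\label{lem:poincare}
The representation $\rho$ of a pattern is discrete and faithful. If $c$ is
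loxodromic, then $\rho$ is convex cocompact, and
\[
F:=S^3\setminus\Bigl(\Fix c\cup\bigcup_s\inte B(n_s)\Bigr)
\]
is a strict fundamental domain for the action of $W$ on the domain of
discontinuity of $\rho(\Gamma_K)$.
\end{lemma}

\begin{proof}
The hyperplanes $n_s^\perp$ form finitely many $\langle c\rangle$-orbits, and
their closures avoid $\Fix c$. So they are locally finite in
$\overline{\HH^4}\setminus\Fix c$. They bound a Coxeter polyhedron
$\Phi=\{x:\langle x,n_s\rangle\leqslant0\text{ for all }s\}$. By Poincar\'e's
theorem \cite[Chapter 5]{VS}, $\rho|_W$ is discrete and faithful, with strict
fundamental domain $\Phi$. The group $\langle c\rangle$ preserves $\Phi$ and
acts on it freely and properly. Hence $\rho$ is discrete and faithful.

Let $c$ be loxodromic. Then $(\Phi\cup F)/\langle c\rangle$ is compact. The
mirrors through a point of $F$ generate a finite group, and the translates of
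$\Phi\cup F$ by that group fill a neighborhood of the point. So $\rho(W)F$ is
contained in the domain of discontinuity $\Omega$. The image of $\Phi\cup F$ in
$(\HH^4\cup\Omega)/\rho(\Gamma_K)$ is compact and dense, so it is everything.
Thus $\Omega=\rho(W)F$ and the quotient is compact, which means that $\rho$ is
convex cocompact.
\end{proof}

\section{Bending the pattern}\label{sec:bending}

\subsection{Prescribing the holonomy along the tube}
We use the bending deformations of Apanasov and of Johnson and Millson; see
\cite{Ap16,JMi}. The point is to have enough of them to move $\tau$ in every
direction of $G^0$.

\begin{lemma}\label{lem:bending}
Let $c_q\in G^0$ converge to $\tau$. For large $q$, there are unit vectors
$(n_s^q)_{s\in S}$ such that $c_qn_s^q=n^q_{\tau s}$, that $n_s^q\to n_s$ for
each $s$, and that $\langle n_s^q,n_t^q\rangle=\langle n_s,n_t\rangle$ for each
edge $st$ of $L$.
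\end{lemma}

\begin{proof}
Call the common square of two consecutive cubes of $T$ a \emph{cross-section}.
Let $p$ be its center and $e$ a unit normal. Both its plane and the sphere of
radius $1/\sqrt6$ about $p$ are orthogonal to the four spheres at its vertices,
because $\frac16+\frac13=\frac12$. The conformal vector field
\[
\xi_{p,e}(x)=2\langle x-p,e\rangle(x-p)-\bigl(|x-p|^2-\tfrac16\bigr)e
\]
generates the rotation about the circle in which this plane meets this sphere.
Its flow therefore fixes the vectors $n_s$ of the four vertices.

By ($*$), there are cross-sections with normal $e$ at the points
$p=g+\frac92e$, for $g\in I_1\times I_2\times I_3$. The map
$p\mapsto\xi_{p,e}$ is a polynomial of degree $2$. By interpolation, the span of
the resulting $81$ fields contains $\xi_{p,e}$ for all $p\in\R^3$ and all
coordinate vectors $e$. So it also contains their derivatives in $p$. At $p=0$,
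the derivative in the direction $u$ is
\[
-2\bigl(\langle u,e\rangle x+\langle x,e\rangle u-\langle x,u\rangle e\bigr).
\]
These fields give the dilation and the rotations. The second derivatives give
the translations, and then the $\xi_{0,e}$ give the special conformal fields.
Hence the $81$ fields span the Lie algebra of $G$.

List these cross-sections and their $\tau$-translates in order along $T$ as
$(R_j)_{j\in\Z}$, with $R_{j+81}=\tau R_j$, and let $\xi_j$ be the field of
$R_j$. Let $L_j$ be the closed part of $L$ between $R_j$ and $R_{j+1}$. For a
real sequence $\alpha=(\alpha_j)$ of period $81$, define $g_j\in G^0$ by
\[
g_0=1,\qquad g_j=g_{j-1}\exp(\alpha_j\xi_j),
\]
and set $n_s(\alpha)=g_jn_s$ for $s\in L_j$. This is well defined, because
$\exp(\alpha_j\xi_j)$ fixes $n_s$ for $s\in L_{j-1}\cap L_j$. Each edge lies in
some $L_j$, so the products along edges are unchanged. Moreover
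$g_{j+81}=g_{81}\tau g_j\tau^{-1}$. Therefore $c(\alpha):=g_{81}\tau$ satisfies
$c(\alpha)n_s(\alpha)=n_{\tau s}(\alpha)$.

The differential of $\alpha\mapsto g_{81}$ at $0$ is
$\alpha\mapsto\sum_{j=1}^{81}\alpha_j\xi_j$, which is surjective. By the
submersion theorem there are $\alpha^q\to0$ with $c(\alpha^q)=c_q$. Take
$n_s^q=n_s(\alpha^q)$.
\end{proof}

\subsection{The representations \texorpdfstring{$\rho_q$}{rho q}}
For a positive integer $q$, put $\mu_q=2\pi\iu/(q-\iu)$ and
\[
X_q=\bigl(\mu_q\zeta+N,\ \re(\mu_q)s\bigr),\qquad
X_q'=\bigl(\iu(\mu_q\zeta+N),\ \re(\iu\mu_q)s\bigr).
\]
These similarity fields commute, and they converge to $\beta$ and $\beta'$. We
have $\re\mu_q=-2\pi/(q^2+1)\neq0$ and
\[
qX_q-X_q'=\bigl(2\pi\iu(\zeta+N/\mu_q),\ 0\bigr).
\]
So $c_q:=\exp X_q$ is a twisting sequence of loxodromic elements, and
$c_q\to\tau$. Let $\Psi_q$ and $\psi_q$ be the maps of Lemma \ref{lem:chart},
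with $R$ so large that $T'\subset\inte V_R$. Let $(n_s^q)$ be given by Lemma
\ref{lem:bending}.

\begin{proposition}\label{prop:rhoq}
For large $q$, $(c_q,(n_s^q))$ is a pattern. Its representation $\rho_q$ is
faithful and convex cocompact, and $\rho_q\to\rho_\infty$. The domain of
discontinuity $\Omega_q$ has an invariant contractible component $\Omega_q^-$.
\end{proposition}

\begin{proof}
The tube $T'$ is disjoint from its translates by $\Lambda\setminus\Z\beta$. By
Lemma \ref{lem:chart}, $\Psi_q$ is therefore injective on $T'$, and it
conjugates $\tau$ to $c_q$. Since $S/\tau$ is finite, all the balls $B(n_s^q)$
lie in $\Psi_q(T')$ for large $q$. Their pullbacks to $T'$ are $\tau$-periodic
and converge smoothly to the $B_s$. In the compact manifold $T'/\tau$, the
pulled back configuration is thus ambient isotopic to the original one, and its
open balls still cover $\Sigma/\tau$. In particular non-adjacent balls are
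disjoint, and Lemma \ref{lem:poincare} applies.

Let $F_q$ be the fundamental domain given by that lemma, and put
\[
P_q=F_q\cap\Psi_q(T),\qquad \Omega_q^-=\rho_q(W)P_q.
\]
Then $P_q$ is open and closed in $F_q$, and it is homeomorphic to $P$ by a map
preserving faces. So $\Omega_q^-$ is invariant, open and closed in $\Omega_q$.

Contractibility follows from Davis's argument \cite[Chapter 8]{Dav}. A compact
subset of $\Omega_q^-$ is covered by the chambers $\rho_q(w)P_q$, with $w$ in a
subgroup generated by finitely many elements of $S$. Order these chambers by the
length of $w$. The chamber of $w\neq1$ meets the union of the earlier ones along
the faces indexed by those $s$ for which $ws$ is shorter than $w$. These
elements $s$ generate a finite group, so they span a simplex of $L$. By Lemma
\ref{lem:chamber}, the union of the corresponding faces is a disc, and the
chamber is contractible. By induction all the partial unions are contractible,
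and hence so is $\Omega_q^-$.
\end{proof}

\begin{corollary}\label{cor:lattice}
The group $\Gamma_K$ is isomorphic to a cocompact lattice in $\Isom(\HH^3)$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:rhoq}, $\Gamma_K$ is Gromov hyperbolic and linear. Let
$\Gamma_0$ be a torsion-free normal subgroup of finite index with
$\rho_q(\Gamma_0)\subset G^0$. Then $\Omega_q^-/\rho_q(\Gamma_0)$ is a closed
orientable aspherical $3$-manifold whose fundamental group $\Gamma_0$ contains
no $\Z^2$. By geometrization it is hyperbolic.

By Mostow rigidity, conjugation on $\Gamma_0$ extends its lattice embedding to a
homomorphism $\Gamma_K\to\Isom(\HH^3)$. The kernel is a finite normal subgroup.
It lies in $W$, hence in a conjugate of a finite special subgroup $W_\Delta$
\cite{Dav}. Being normal, it lies in $W_\Delta\cap W_{\tau^k\Delta}$ for every
$k$. This intersection is trivial for large $k$.
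\end{proof}

\section{Components of the deformation space}\label{sec:components}

\subsection{Admissible representations}
Write $\Gamma=\Gamma_K$. Limits of discrete and faithful representations of
$\Gamma$ are discrete and faithful. By Corollary \ref{cor:lattice}, $\Gamma$
does not split over a virtually abelian subgroup, so $\DD(\Gamma)$ is a compact
Hausdorff space \cite{Mor,BF}; see also \cite[Section 11]{Kap}.

Fix $o\in\HH^4$ and a finite generating set of $\Gamma$. Let $\RR$ be the
compact set of discrete and faithful representations for which every generator
moves $o$ by at most $C$. We take $C$ so large that $\RR\to\DD(\Gamma)$ is
surjective and $\RR$ contains $\rho_\infty$ and the $\rho_q$. The fibers of this
map are connected, because displacement functions are convex and $G^0\to\HH^4$
has connected fibers. Hence the components of $\RR$ are exactly the preimages of
those of $\DD(\Gamma)$.

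\begin{definition}
A representation $\rho\in\RR$ is \emph{admissible} if $\rho(\tau)\in G^0$ and
there are unit spacelike vectors $(n_s)_{s\in S}$ such that:
\begin{enumerate}[label=(A\arabic*)]
\item $\rho(s)$ is the reflection in $n_s$, and $\rho(\tau)n_s=n_{\tau s}$;
\item $\langle n_s,n_t\rangle=-\cos(\pi/m_{st})$ for every edge $st$ of $L$;
\item $n_s+n_t$ is future causal for all distinct non-adjacent $s,t$.
\end{enumerate}
\end{definition}

The representations $\rho_q$ and $\rho_\infty$ are admissible. Condition (A3)
allows tangent balls.

\begin{lemma}\label{lem:admissible}
The set $\RR_0$ of admissible representations is compact and is a union of
components of $\RR$. On $\RR_0$, the vectors $n_s$ are unique and depend
continuously on $\rho$.
\end{lemma}

\begin{proof}
The trace of an involution takes finitely many values. So the set $\RR_1$ of
those $\rho$ for which $\rho(\tau)\in G^0$ and every $\rho(s)$ is a hyperplane
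reflection is open and closed in $\RR$. The choices of $(n_s)$ satisfying (A1)
form a finite covering $\widetilde\RR_1\to\RR_1$.

For an edge $st$, the element $\rho(st)$ has order $m_{st}$. Hence
$\langle n_s,n_t\rangle=\pm\cos(\pi/m_{st})$ is locally constant on
$\widetilde\RR_1$. For distinct non-adjacent $s,t$, the element $\rho(st)$ has
infinite order and lies in a discrete group, so it is not elliptic. Therefore
$|\langle n_s,n_t\rangle|\geqslant1$ and $n_s\neq\pm n_t$. It follows that
exactly one of the four vectors $\pm n_s\pm n_t$ is future causal, and the
corresponding choice of signs is locally constant on $\widetilde\RR_1$.

Thus (A2) and (A3) define an intersection of open and closed subsets of
$\widetilde\RR_1$. This intersection is compact and is a union of components. It
maps injectively to $\RR_1$, because (A3) determines the signs. Finally, each
component of a finite covering maps onto a component of the base.
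\end{proof}

\subsection{The necklace of a representation}
Choose three consecutive cross-sections $R^-,R^0,R^+$ in a straight part of $T$,
ordered in the direction of $\tau$. Let $s_{-1},s_0,s_1$ be vertices of these
squares on a line parallel to the tube. Join $s_1$ to $\tau s_{-1}$ by a
shortest edge path in the closed part of $L$ between $R^+$ and $\tau R^-$.
Extend periodically to obtain a path $(s_j)_{j\in\Z}$ with $s_{j+m}=\tau s_j$.
Non-consecutive vertices of this path are distinct and non-adjacent. The path
projects to a simple closed curve on $\Sigma/\tau$ which generates
$\pi_1(T/\tau)$. Such a curve is isotopic in $T'/\tau$ to the core $K$.

Regard $o$ as a future unit vector. For $\rho\in\RR_0$, put
\[
c=\rho(\tau),\qquad B_j=B(n_{s_j}),\qquad
A_j=B\bigl(n_{s_j}+\varepsilon\,c^{\lfloor j/m\rfloor}o\bigr).
\]
By compactness of $\RR_0$ and periodicity, we can fix $\varepsilon>0$ such that,
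for this and all smaller values and for all $\rho\in\RR_0$, the perturbed
vectors are spacelike and (N2) holds. A future null vector has negative product
with a future timelike vector, so $A_j\subset\inte B_j$. Condition (N3) follows
from (A3), and $c$ is not elliptic because $\rho$ is discrete and faithful. We
obtain a continuous family of necklaces of period $m$ over $\RR_0$. Let
$E(\rho)$ be the exterior of the necklace of $\rho$.

\subsection{Proof of Theorem \ref{thm:knots}}
The group $\Gamma_K$ is a lattice by Corollary \ref{cor:lattice}. Let $\DD_0$ be
the image of $\RR_0$, which is a union of components by Lemma
\ref{lem:admissible}. Each component of $\RR_0$ is compact, so $E$ is constant
on it by Corollary \ref{cor:continuum}. Hence $E$ descends to $\DD_0$ and
satisfies (1).

For $\rho_\infty$, letting $\varepsilon$ decrease to $0$ isotopes
$\bigcup_jA_j$, periodically and inside $T'$, to $\bigcup_jB_{s_j}$. The latter
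is a regular neighborhood of the polygonal line $(s_j)$. So the image of
$\bigcup_jA_j$ in $V_R/\Lambda$ is an embedded solid torus with exterior $Y$.
The necklaces of the $\rho_q$ converge to that of $\rho_\infty$, and $(c_q)$ is
twisting. Corollary \ref{cor:filling} gives $E(\rho_q)\cong Y(q)$ for large $q$.
Together with Proposition \ref{prop:rhoq}, this proves (2). \qed

\subsection{Proof of Theorem \ref{thm:main}}
By Myers \cite{Mye}, every closed curve in $T^2\times I$ is homotopic to a knot
whose exterior is irreducible, boundary irreducible, atoroidal and anannular.
Such an exterior is hyperbolic by Thurston's hyperbolization theorem. Choose
such a knot $K$ homotopic to $\beta$, and let $\Gamma=\Gamma_K$.

For large $q$ the manifold $Y(q)$ is hyperbolic, with $\vol Y(q)<\vol Y$ and
$\vol Y(q)\to\vol Y$. Pass to a subsequence along which these volumes are
distinct. By Theorem \ref{thm:knots}, the corresponding $\rho_q$ lie in distinct
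components of $\DD(\Gamma)$. A compact locally connected space has finitely many
components, which gives the last assertion. \qed

\subsection{Proof of Theorem \ref{thm:conformal}}
By Proposition \ref{prop:rhoq}, $\Omega_q^-/\rho_q(\Gamma')$ is a closed
aspherical $3$-manifold with fundamental group $\Gamma'$. It is homotopy
equivalent to $M$, hence orientable. By geometrization and Mostow rigidity it is
diffeomorphic to $M$. This proves (1), and shows that
$\rho_q(\Gamma')\subset G^0$.

Let $M_q^+=(\Omega_q\setminus\Omega_q^-)/\rho_q(\Gamma')$. Taking the quotient
by all of $\Gamma$ gives a map
\[
f\colon M_q^+\longrightarrow(F_q\setminus P_q)/\langle c_q\rangle
\subset Q(c_q)\setminus\psi_q(T/\tau).
\]
The last space deformation retracts onto
$E_q:=Q(c_q)\setminus\inte\psi_q(T'/\tau)\cong Y(q)$. Since $E_q$ is disjoint
from all the balls, $f$ restricts to a covering over $E_q$, of degree
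$[\Gamma:\Gamma']$. Let $\widehat E_q$ be a component of $f^{-1}(E_q)$. Its
boundary tori are $\pi_1$-injective in $M_q^+$, because they remain
$\pi_1$-injective after composition with $f$.

Thus $\widehat E_q$ is a hyperbolic submanifold bounded by incompressible tori.
By uniqueness of the prime and torus decompositions, it is homeomorphic to one
of the hyperbolic pieces of $M_q^+$. Its volume is $d_q\vol Y(q)$ for an integer
$1\leqslant d_q\leqslant[\Gamma:\Gamma']$, and these numbers take infinitely
many values. A closed $3$-manifold has finitely many hyperbolic pieces, so (2)
follows.

Finally, by structural stability \cite{Sul}, \cite[Theorem 1.1]{Ap16}, every
representation close to a convex cocompact one is topologically conjugate to it
on $S^3$. So the homeomorphism type of the quotient of the domain of
discontinuity is constant on each component of $\CC(\Gamma')$. By (2), the
$\rho_q|_{\Gamma'}$ meet infinitely many components. \qed

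\appendix

\section{Calculation of the sphere pattern}\label{apdx}

\begin{proof}[Proof of Lemma \ref{lem:angles}]
The number $a$ satisfies $a^2-3a+\frac12=0$. For adjacent centers,
\eqref{eq:gram} gives the following values.
\[
\begin{array}{c|l|c}
\text{types}&d^2&\langle n_s,n_t\rangle\\\hline
\mathrm{I,I}&1=3r_1^2&-1/2\\[2pt]
\mathrm{II,II}&2a^2=3r_2^2&-1/2\\[2pt]
\mathrm{I,II}&\frac12-a+a^2=\frac13+\frac23a^2=r_1^2+r_2^2&0\\[2pt]
\mathrm{II,III}&a^2=r_2^2+r_3^2&0
\end{array}
\]
For non-adjacent centers, we use $0.177<a<0.178$, $r_1<0.578$, $r_2<0.146$ and
$r_3<0.103$.
\begin{itemize}
\item For types I and I, $d\geqslant\sqrt2>2r_1$.
\item For types I and II,
$d\geqslant\bigl((\frac12+a)^2+\frac14\bigr)^{1/2}>0.84>r_1+r_2$.
\item For types I and III, $d\geqslant1/\sqrt2>0.7>r_1+r_3$.
\item For opposite centers of type II in one square, $d=2a>2r_2$.
\item The balls of types II and III lie within distance $a+r_2<0.324$ of the
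center of their square. The centers of distinct squares are at distance at least
$1/\sqrt2>2\cdot0.324$.
\end{itemize}
In every case the two balls are disjoint.
\end{proof}

\end{document}
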